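\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\snd}{\mathsf{c}}
\newcommand{\pr}{\mathsf{p}}
\newcommand{\step}[1]{\par\medskip\noindent{\bf \# #1}\par\smallskip}

\title{Discrete shock profiles for systems of conservation laws:\\ weak shocks of any speed, and strong shocks.}
\author{Claude}
\date{Autonomous unpublished manuscript}

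\begin{document}
\maketitle

\begin{abstract}
In this paper, we construct travelling waves for conservative finite difference schemes approximating hyperbolic systems. Such waves were known for weak shocks whose speed, measured in cells per time step, is rational or Diophantine. The remaining speeds raise a problem of small divisors. For dissipative first order schemes, and for the Lax-Friedrichs scheme, we prove that every weak Lax shock has a continuous profile, stable under perturbations of zero mass. There is no arithmetic condition, and the threshold on the strength is uniform in the speed. The main step is an energy estimate averaged over the position of the wave inside a cell, which regularity in this variable turns into a pointwise bound. By a degree argument in a slab, we also construct profiles of arbitrary strength, at every rational speed, for the Lax-Friedrichs and Godunov schemes in isentropic gas dynamics.
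\end{abstract}
\noindent{\bf AMS Class. No:} {35L65, 35L67, 65M06, 35C07}

\section{Introduction.}

In this paper, we are interested in the way a numerical scheme transports a shock wave of a hyperbolic system $\partial_t u+\partial_x f(u)=0$, $u\in\R^d$. We choose units in which the space step and the time step are equal to one, so that speeds are counted in cells per time step. A conservative scheme reads
\begin{equation}\label{eq:scheme}
u_j^{n+1}=u_j^n-F(u^n_{j-N+1},\dots,u^n_{j+N})+F(u^n_{j-N},\dots,u^n_{j+N-1}),\qquad F(u,\dots,u)=f(u).
\end{equation}
For functions of $x\in\R$, and likewise for sequences, we write
\begin{gather*}
T_yU(x)=U(x+y),\qquad \Delta=I-T_{-1},\\
F[U]=F(T_{1-N}U,\dots,T_NU),\qquad H[U]=U-\Delta F[U].
\end{gather*}
Thus \eqref{eq:scheme} is $u^{n+1}=H[u^n]$. The basic example is the Lax-Friedrichs scheme
\begin{equation}\label{eq:LF}
u_j^{n+1}=\tfrac12\left(u_{j-1}^n+u_{j+1}^n\right)-\tfrac12\left(f(u^n_{j+1})-f(u^n_{j-1})\right).
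\end{equation}

Since the computations of Lax \cite{Lax54}, a computed shock has been expected to settle into a fixed shape moving across the grid. For scalar equations and monotone schemes, such travelling waves exist for all speeds and strengths, thanks to the comparison principle, see \cite{Jennings} and the survey \cite{Serre07}. Systems have no comparison principle, and the known results depend on the arithmetic of the speed $s$. Majda and Ralston \cite{MR} treat $s=p/q$, for shocks weaker than a threshold which depends on $q$. Michelson \cite{Michelson} extends this to third order schemes. Liu and Yu \cite{LY} treat weak shocks with Diophantine speed. Serre \cite{Serre96,Serre07} has pointed out the small divisors of the irrational case, together with an obstruction to a theory in $BV$ which would be uniform in $s$. Baiti, Bressan and Jenssen \cite{BBJ} have shown on an example that the variation of the tail is indeed very sensitive to $s$. These phenomena are absent when time is continuous \cite{Benzoni}.

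To our knowledge, it has remained open whether all sufficiently weak shocks have a profile, even for \eqref{eq:LF}. For strong shocks of systems, profiles are known in special situations such as steady shocks of the Godunov scheme \cite{BGS,Serre07}, and the stability theory takes their existence as a hypothesis \cite{Godillon,Coeuret}. We address both questions. Here is the object we look for.

\begin{definition}\label{def:profile}
Let $u_-\neq u_+$ and $s\in\R$ satisfy $f(u_+)-f(u_-)=s(u_+-u_-)$. A \emph{discrete shock profile} is a function $U:\R\to\R^d$ such that
\begin{equation}\label{eq:profile}
\forall x\in\R,\qquad U(x-s)=H[U](x),
\end{equation}
and $U(x)\to u_\pm$ as $x\to\pm\infty$.
\end{definition}

Then $u_j^n=U(x_0+j-sn)$ solves \eqref{eq:scheme} for every $x_0$. When $s=p/q$, it is enough to construct $U$ on $q^{-1}\Z$ and to extend it as a step function.

For weak shocks, we assume that $f$ and $F$ are smooth near a state $u_0$, and we make two hypotheses. We denote by $\partial_lF$ the derivative of $F$ with respect to its argument of index $l\in\{1-N,\dots,N\}$.
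\begin{enumerate}
\item[(H1)] The matrix $f'(u_0)$ has real simple eigenvalues $a_1(u_0)<\dots<a_d(u_0)$, and the $k$-th field is genuinely nonlinear at $u_0$.
\item[(H2)] The matrices $A_l^0=\partial_lF(u_0,\dots,u_0)$ commute with $f'(u_0)$. There is $\nu>0$ such that the eigenvalues $\widehat P_i(\zeta)$ of $I-(1-e^{-\mathrm i\zeta})\sum_le^{\mathrm il\zeta}A_l^0$ satisfy
\[
\forall\zeta\in\R,\qquad |\widehat P_i(\zeta)|^2\leq1-\nu\,|1-e^{-\mathrm i\zeta}|^2 .
\]
\end{enumerate}
Hypothesis (H2) says that the scheme is dissipative and of first order. It holds for the upwind scheme if all $a_i(u_0)\in(0,1)$, and for $F(u,u')=\frac12(f(u)+f(u'))-\frac\alpha2(u'-u)$ if all $a_i(u_0)^2<\alpha<1$. A \emph{Lax $k$-shock} is a triple as in Definition \ref{def:profile} with $a_k(u_+)<s<a_k(u_-)$.

Before stating the results, we explain heuristically where the small divisors come from, and why they can be avoided. In the tail of the profile, a mode $e^{\mathrm i\xi x}$ of a family $i\neq k$ obeys the dispersion relation $e^{-\mathrm is\xi}=\widehat P_i(\xi)$. Whenever $\omega_n=\mathrm{dist}(ns,\Z)$ is small, there is a root near $2\pi n$ whose imaginary part is of order $\omega_n^2$. A source in conservation form excites this mode with an amplitude of order $\omega_n$. The resulting wave has size $\omega_ne^{-c\,\omega_n^2|x|}$. Its $L^1$ norm is of order $1/\omega_n$, but its $L^2$ norm is of order one. We should therefore work in $L^2$, and ask for no rate of decay.

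Now write $x=j+\theta$, where $j\in\Z$ is the cell and $\theta\in[0,1)$ is the \emph{phase}. An $L^2$ estimate controls only an average over $\theta$, whereas the nonlinearity requires a bound for each $\theta$. Bouin and Calvez \cite{BC} face a difficulty of this kind for the cane toads equation, where the maximum principle bounds only the integral of the density over a trait. They observe that the nonlocal term commutes with differentiation in the trait. The derivative then satisfies an energy estimate too, and an interpolation inequality in the trait gives the pointwise bound. Our argument has a similar step, with the phase as the trait. The only term of \eqref{eq:profile} which couples different phases is $T_{-s}$, and it commutes with $\partial_\theta$ whatever the value of $s$.

\begin{theorem}\label{thm:weak}
Assume {\rm (H1)-(H2)} and fix an integer $m\geq1$. There exist $\kappa>0$ and $C$ such that the following holds for \emph{every} Lax $k$-shock $(u_-,u_+,s)$ with $|u_\pm-u_0|\leq\kappa$. Set $\sigma=|u_+-u_-|$.
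\begin{enumerate}
\item[(i)] There exist a continuous discrete shock profile $U$ and $\eps\in[\sigma/C,C\sigma]$ such that
\[
\left\Vert U-u_--\frac{u_+-u_-}{1+e^{-\eps x}}\right\Vert_{H^m(\R)}\leq C\sigma^{3/2}.
\]
\item[(ii)] If $x_0\in\R$ and $u_j^0=U(x_0+j)+w_j^0-w_{j-1}^0$ with $\Vert w^0\Vert_{\ell^1}\leq\sigma/C$, then the solution of \eqref{eq:scheme} satisfies
\[
\sum_{n\geq0}\sum_{j\in\Z}\left|u_j^n-U(x_0+j-sn)\right|^2\leq C\sigma^{-1}\Vert w^0\Vert_{\ell^1}^2 .
\]
\end{enumerate}
Statement (i) also holds for the Lax-Friedrichs scheme, under {\rm (H1)} and $\max_i|a_i(u_0)|<1$.
\end{theorem}

Our second result has no smallness assumption. It concerns isentropic gas dynamics,
\begin{equation}\label{eq:gas}
u=(\rho,\rho\sv),\qquad f(u)=(\rho\sv,\rho\sv^2+\pr),\qquad \pr=\pr_0\rho^\gamma,\quad \pr_0>0,\quad\gamma>1 .
\end{equation}

\begin{theorem}\label{thm:strong}
Consider a Lax shock of \eqref{eq:gas} of arbitrary strength, with $\rho_\pm>0$ and rational speed $s$. Let $\sv_{\rm up}$ be the velocity on the side of lower density, and
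\[
\Gamma=|s|+\frac{\gamma+1}{\min(\gamma-1,2)}\,|\sv_{\rm up}-s| .
\]
If $\Gamma<1$, the Lax-Friedrichs scheme has a discrete shock profile. If $\Gamma<\frac12$, so has the Godunov scheme.
\end{theorem}

The number $\Gamma$ is at most $C(\gamma)\max_{i,\pm}|a_i(u_\pm)|$. The assumption is thus a CFL condition, with a Courant number which does not depend on the shock.

\begin{remark}
Several tools are borrowed. The integrated variable and the weighted energy method come from the stability theory of viscous shocks \cite{MN,Goodman}, and were used for discrete shocks in \cite{LX}. The pair of norms in Section \ref{sec:damped} is in the spirit of \cite{AH}. Theorem \ref{thm:strong} follows the construction of \cite{BC}, which goes back to \cite{BNS}: a slab, a normalization which locates the front, and a topological degree. The entropy flux is combined with a degree in \cite{Mock} for viscous profiles, and its sign at a boundary appears in \cite{DL}.
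\end{remark}

\begin{remark}
We do not claim that the profiles are unique or of bounded variation. Strong shocks with irrational speed are not covered. Neither are strong shocks of the full Euler system, for which we have no compact invariant region. Its weak shocks fall under Theorem \ref{thm:weak}.
\end{remark}

Section \ref{sec:approx} describes an approximate profile. In Section \ref{sec:damped}, we solve a damped problem, with bounds independent of the damping and of $s$. Theorem \ref{thm:weak} is proved in Section \ref{sec:weak}. Section \ref{sec:strong} gives a general existence result for strong shocks. The two Appendices deal with the Lax-Friedrichs scheme and with gas dynamics.

\section{The approximate profile.}\label{sec:approx}

Until the end of Section \ref{sec:weak}, the constants $C$ and those implied by $O(\cdot)$ depend only on $f,F,u_0,m$. The radius $\kappa$ is decreased finitely many times.

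Let $r_i(u)$ be unit right eigenvectors of $f'(u)$, depending smoothly on $u$, and let $\ell_i(u)$ be the dual basis. We orient $r_k$ so that $\nabla a_k\cdot r_k=\ell_kf''(r_k,r_k)>0$. After a linear change of variables, $(r_i(u_0))_i$ is the canonical basis. Then $A_l^0=\mathrm{diag}(\alpha_{il})$, with $\sum_l\alpha_{il}=a_i(u_0)$. With $[u]=u_+-u_-$, we recall the classical expansions for weak Lax shocks \cite{Dafermos}:
\begin{equation}\label{eq:lax}
[u]=-\sigma r_k(u_-)+O(\sigma^2),\qquad s=\tfrac12\left(a_k(u_-)+a_k(u_+)\right)+O(\sigma^2).
\end{equation}

The numerical viscosity is the matrix
\[
B=-\tfrac{s^2}2I-\sum_l\left(l-\tfrac12\right)\partial_lF(u_-,\dots,u_-).
\]
When $u_-=u_0$ and $s=a:=a_k(u_0)$, one has $\ell_kBr_k=\beta:=\frac12(a-a^2)-\sum_ll\alpha_{kl}$. Since $|\widehat P_k(\zeta)|^2=1-2\beta\zeta^2+O(\zeta^3)$, (H2) gives $\beta\geq\nu/2$. By continuity, $\ell_kBr_k\geq\nu/4$ at $u_-$. We can thus define, all functions being evaluated at $u_-$,
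\[
\eps=-\frac{\ell_kf''([u],[u])}{2\,\ell_kB[u]},\qquad y=\sum_{i\neq k}\frac{\ell_i\left(\frac12f''([u],[u])+\eps B[u]\right)}{a_i-s}\,r_i .
\]
By \eqref{eq:lax}, $\sigma/C\leq\eps\leq C\sigma$ and $y=O(\eps^2)$. These choices ensure that
\begin{equation}\label{eq:choice}
\tfrac12f''(u_-)([u],[u])+\eps B[u]-(f'(u_-)-s)y=0 .
\end{equation}
We set
\[
\phi(x)=\frac1{1+e^{-\eps x}},\qquad\psi=\phi(1-\phi),\qquad V=u_-+\phi[u]+\psi y,\qquad\overline U(x)=\int_{x-1}^xV .
\]
Note that $\phi'=\eps\psi$, $|\psi'|\leq\eps\psi$ and $\frac14e^{-\eps|x|}\leq\psi\leq e^{-\eps|x|}$. We average $V$ over a cell so that the error is the difference of a localized function. Indeed,
\begin{equation}\label{eq:residual}
H[\overline U]-T_{-s}\overline U=\Delta\cE,\qquad\text{where}\quad\cE(x)=\int_{x-s}^xV-F[\overline U](x)-su_-+f(u_-).
\end{equation}

\begin{proposition}[{\bf Properties of the approximate profile}]\label{prop:approx}
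Let $c_i=a_i(V)-s$.
\begin{enumerate}
\item[(i)] For $1\leq n\leq m+2$, $|V^{(n)}|+|\overline U^{(n)}|\leq C\eps^{n+1}\psi$. In particular $|c_i'|\leq C\eps^2\psi$.
\item[(ii)] For $i\neq k$, $1/C\leq|c_i|\leq C$. Moreover $|c_k|\leq C\eps$, $c_k'\leq-\eps^2\psi/C$, and there is a constant $C_0$ such that $|c_k(x)|\geq\eps/C$ for $|x|\geq C_0/\eps$.
\item[(iii)] For $0\leq n\leq m$, $|\cE^{(n)}|\leq C\eps^3\psi$.
\end{enumerate}
\end{proposition}

\begin{proof}[{\bf Proof of Proposition \ref{prop:approx}}]
We have $V'=\eps\psi\left([u]+(1-2\phi)y\right)$. This gives (i) and, with \eqref{eq:lax}, the upper bound on $c_k'$. By \eqref{eq:lax} again, $\eps/C\leq\mp c_k(\pm\infty)\leq C\eps$. By (i), $|c_k(x)-c_k(\pm\infty)|\leq C\eps e^{-\eps|x|}$ for $\pm x\geq0$. Together with strict hyperbolicity, this proves (ii).

For (iii), Taylor's formula gives
\[
\int_{x-s}^xV=sV-\tfrac{s^2}2V'+O(\eps^3\psi),\qquad T_l\overline U=V+\left(l-\tfrac12\right)V'+O(\eps^3\psi).
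\]
Hence $\cE=-f_s(V)+BV'+O(\eps^3\psi)$, where $f_s(u)=f(u)-f(u_-)-s(u-u_-)$. The function $t\mapsto f_s(u_-+t[u])$ vanishes at $t=0$ and $t=1$, and its second derivative is $f''(u_-)([u],[u])+O(\eps^3)$. Therefore
\[
f_s(V)=\psi\left(-\tfrac12f''(u_-)([u],[u])+(f'(u_-)-s)y+O(\eps^3)\right),
\]
and \eqref{eq:choice} settles the case $n=0$. Next, $\cE'=(s-f'(V))V'+O(\eps^3\psi)$, and $(s-f'(V))[u]=O(\eps^2)$ by the Rankine-Hugoniot relation. This settles $n=1$. For $n\geq2$, both $\int_{x-s}^xV^{(n)}$ and $F[\overline U]^{(n)}$ are $O(\eps^3\psi)$ by (i).
\end{proof}

\section{Solving a damped problem.}\label{sec:damped}

We look for $U=\overline U+\Delta w$. Set $A_l=(\partial_lF)[\overline U]$ and, for $\delta\in[0,1]$,
\[
\cL_\delta w=(1+\delta)T_{-s}w-w+\sum_lA_lT_l\Delta w,\qquad\cN(v)=F[\overline U+v]-F[\overline U]-\sum_lA_lT_lv .
\]
By \eqref{eq:residual},
\begin{equation}\label{eq:link}
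T_{-s}U-H[U]=\Delta\left(\cL_\delta w+\cN(\Delta w)-\cE\right)-\delta\,T_{-s}\Delta w .
\end{equation}
When $\delta=0$, the function $w$ has no reason to decay. In this Section we solve
\begin{equation}\label{eq:damped}
\cL_\delta w=\cE-\cN(\Delta w)
\end{equation}
for $\delta\in(0,1]$, and we bound $\Delta w$ independently of $\delta$.

We denote by $\Vert\cdot\Vert$ the norm of $L^2(\R)$. With $I_j=[j,j+1)$, we let $\Vert g\Vert_{p,q}$ be the $\ell^p$ norm of the sequence $\left(\Vert g\Vert_{L^q(I_j)}\right)_{j\in\Z}$. The first index refers to the cell and the second to the phase. We shall often use H\"older's inequality in both indices, together with
\begin{equation}\label{eq:psi}
\Vert\psi\Vert_{1,\infty}\leq C\eps^{-1},\qquad\Vert\psi\Vert_{2,\infty}\leq C\eps^{-1/2}.
\end{equation}

\subsection{An averaged estimate for one field.}

Let $P_i=I-\sum_l\alpha_{il}T_l\Delta$ and $b_i=a_i(V)-a_i(u_0)=O(\kappa)$. By (H2) and Plancherel's theorem,
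\begin{equation}\label{eq:dissip}
\Vert P_iz\Vert^2\leq\Vert z\Vert^2-\nu\Vert\Delta z\Vert^2 .
\end{equation}
We set $\lambda_i=1$ for $i\neq k$ and $\lambda_k=\eps$. This is the size of $c_i$. We also define the norm
\[
X_i(z)=\left(\Vert\Delta z\Vert^2+\lambda_i\Vert z\Vert_{\infty,2}^2+\delta\Vert z\Vert^2\right)^{1/2}.
\]

\begin{lemma}[{\bf A priori estimate, scalar case}]\label{lem:scalar}
Let $\delta\in(0,1]$, and let the real valued function $z\in L^2(\R)$ solve
\begin{equation}\label{eq:scalar}
(1+\delta)T_{-s}z=P_iz-b_i\Delta z+G,\qquad G=g+\Delta h+\tilde g .
\end{equation}
Then $X_i(z)\leq CY$, where $Y=\lambda_i^{-1/2}\Vert g\Vert_{1,2}+\Vert h\Vert+\delta^{-1/2}\Vert\tilde g\Vert$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lem:scalar}}]
We drop the index $i$ and write
\[
X=X(z),\qquad E=\Vert\Delta z\Vert,\qquad M=\Vert z\Vert_{\infty,2},\qquad Z=\eps X^2+XY+Y^2 .
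\]
Since $\eps$ is small, it is enough to prove $X^2\leq CZ$. We shall use the identity $2z\Delta z=\Delta(z^2)+(\Delta z)^2$ and the bounds
\begin{equation}\label{eq:dual}
\Vert G\Vert\leq CY,\qquad\left|\int\chi G\right|\leq X(\chi)\,Y\quad\text{for all }\chi\in L^2(\R).
\end{equation}

\step{Step 1: The energy estimate.}
We take the squared norm of \eqref{eq:scalar}:
\[
(1+\delta)^2\Vert z\Vert^2=\Vert Pz\Vert^2-2\int b\,Pz\,\Delta z+2\int G\,Pz+\Vert G-b\Delta z\Vert^2 .
\]
We have $X(Pz)\leq CX$ and $\Vert Pz-z\Vert\leq CE$. As $c-b$ is constant,
\[
-2\int b\,Pz\,\Delta z=-\int b\,\Delta(z^2)+O(\kappa E^2)=\int(T_1c-c)z^2+O(\kappa E^2).
\]
For small $\kappa$, \eqref{eq:dissip} and \eqref{eq:dual} then give
\[
2\delta\Vert z\Vert^2+\frac\nu2E^2\leq\int(T_1c-c)z^2+C(XY+Y^2).
\]
If $i=k$, then $T_1c-c\leq-\eps^2\psi/C$. If $i\neq k$, then $|T_1c-c|\leq C\eps^2\psi$, and $\eps^2\int\psi z^2\leq C\eps M^2\leq C\eps X^2$ by \eqref{eq:psi}. In both cases,
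\begin{equation}\label{eq:step1}
\delta\Vert z\Vert^2+E^2+\eps^2\int\psi z^2\leq CZ .
\end{equation}
It remains to estimate $\lambda M^2$.

\step{Step 2: Localization near a maximal cell.}
Choose $j$ with $\Vert z\Vert_{L^2(I_j)}\geq M/2$. Let $\mu=\vartheta\lambda$, where $\vartheta\in(0,1)$ will be fixed at the end. Constants which depend on $\vartheta$ are written $C_\vartheta$. Let $J$ and $J'$ be the intervals of center $j$ and radii $2/\mu$ and $3/\mu$. For every integer $n$, one has $\Vert z\Vert_{L^2(I_j)}\leq\Vert z\Vert_{L^2(I_{j+n})}+|n|^{1/2}E$. We square this and average over $|n|\leq1/\mu$, to get
\begin{equation}\label{eq:step2}
\lambda M^2\leq8\lambda\mu\int_Jz^2+\frac8\vartheta E^2 .
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\lambda\mu\int_Jz^2\leq C\mu M^2+C_\vartheta Z .
\end{equation}
If $i=k$ and $J'$ meets $[-C_0/\eps,C_0/\eps]$, then $\psi\geq1/C_\vartheta$ on $J$ and $\lambda\mu\leq\eps^2$, so that \eqref{eq:claim} follows from \eqref{eq:step1}. In all other cases, $c$ has a constant sign on $J'$ and $|c|\geq\lambda/C$ there. We assume this in the next step.

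\step{Step 3: The flux of energy through $J$.}
Fix a smooth nondecreasing function $\Omega$ such that $\Omega'\geq1$ on $[-2,2]$ and $\Omega'=0$ outside $[-3,3]$. Let $\omega(x)=\Omega(\mu(x-j))$. With $h_0=-\sum_l\alpha_{il}(T_l-I)z$, which satisfies $\Vert h_0\Vert\leq CE$, equation \eqref{eq:scalar} becomes
\[
(1+\delta)T_{-s}z=z+\left(-(s+c)\Delta z+\Delta h_0+G\right).
\]
The last bracket has norm at most $C(E+Y)$. We square, multiply by $\omega$, integrate, and use \eqref{eq:step1}. This yields
\begin{equation}\label{eq:flux}
\int\Big(T_s\omega-\omega-(T_1-I)\big((s+c)\omega\big)\Big)z^2=2\int\omega z\,(\Delta h_0+G)+O(Z).
\end{equation}
The factor of $z^2$ on the left is equal to
\[
(T_s\omega-\omega)-(s+c)(T_1\omega-\omega)-(T_1c-c)\,T_1\omega=-c\,\omega'+O(\mu^2)+O(\eps^2\psi),
\]
where the term $O(\mu^2)$ is supported in an interval of length $C/\mu$. The left side of \eqref{eq:flux} is therefore $-\int c\,\omega'z^2+O(\mu M^2+Z)$. For the right side, we note that $\Vert\Delta(\omega z)\Vert\leq C(E+\mu^{1/2}M)$. In particular $X(\omega z)\leq CX$, and
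\[
\left|\int\omega z\,(\Delta h_0+G)\right|\leq C(E+\mu^{1/2}M)E+CXY\leq C(\mu M^2+Z).
\]
Since $\left|\int c\,\omega'z^2\right|\geq C^{-1}\lambda\mu\int_Jz^2$, the claim \eqref{eq:claim} is proved.

Combining \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:claim}, we obtain $\lambda M^2\leq C\vartheta\lambda M^2+C_\vartheta Z$. We fix $\vartheta$ such that $C\vartheta\leq\frac12$. Then $X^2\leq CZ$.
\end{proof}

\subsection{Uniform bound for the linearized system.}

\begin{lemma}[{\bf A priori estimate, systems}]\label{lem:system}
For $\delta\in(0,1]$, the operator $\cL_\delta$ is invertible on $L^2(\R;\R^d)$. If $w\in L^2$ and $\cL_\delta w=g+\tilde g$, then
\begin{equation}\label{eq:system}
\Vert\Delta w\Vert+\delta^{1/2}\Vert w\Vert\leq C\left(\eps^{-1/2}\Vert g\Vert_{1,2}+\delta^{-1/2}\Vert\tilde g\Vert\right).
\end{equation}
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lem:system}}]
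Let $R(x)$ be the matrix with columns $r_i(V(x))$. Then $R=I+O(\kappa)$, $R'=O(\eps^2\psi)$ and $R''=O(\eps^3\psi)$. We write $w=Rz$ and $X=\sum_iX_i(z_i)$, so that $\Vert z\Vert_{\infty,2}\leq\eps^{-1/2}X$. The symbol $\mathcal R$ stands for any sum of a bounded number of terms $O(\eps^2\psi)T_l\Delta z$ and $O(\eps^3\psi)T_lz$, with integers $|l|\leq N+1$. By \eqref{eq:psi},
\begin{equation}\label{eq:remainder}
\Vert\mathcal R\Vert_{1,2}\leq C\eps^{3/2}\Vert\Delta z\Vert+C\eps^2\Vert z\Vert_{\infty,2}\leq C\eps^{3/2}X .
\end{equation}

Set $\widetilde A_l=R^{-1}\partial_lF(V,\dots,V)R$. By consistency, $\sum_l\widetilde A_l=\mathrm{diag}(a_i(V))$. We have
\begin{gather*}
T_l\Delta w=R\,T_l\Delta z+R'z+\mathcal R,\qquad A_l=R\widetilde A_lR^{-1}+O(\eps^2\psi),\\
(T_{-s}R)^{-1}R=I+sR^{-1}R'+O(\eps^3\psi).
\end{gather*}
Multiplying the equation by $(T_{-s}R)^{-1}$, we thus get
\[
(1+\delta)T_{-s}z=z-\sum_l\widetilde A_lT_l\Delta z-\mathrm{diag}(c_i)R^{-1}R'z+\mathcal R+(T_{-s}R)^{-1}(g+\tilde g).
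\]
Since $\widetilde A_l'=O(\eps^2\psi)$, one also has
\[
\sum_l\widetilde A_lT_l\Delta z=\sum_lA_l^0T_l\Delta z+\mathrm{diag}(b_i)\Delta z-\Delta h+\mathcal R,\qquad h=-\sum_l(\widetilde A_l-A_l^0)(T_l-I)z ,
\]
and $\Vert h\Vert\leq C\kappa X$. Each component $z_i$ therefore solves an equation of the form \eqref{eq:scalar}. As $|c_i|\leq C\lambda_i$, the coupling term satisfies
\[
\lambda_i^{-1/2}\left\Vert c_i\,(R^{-1}R'z)_i\right\Vert_{1,2}\leq C\eps\Vert z\Vert_{\infty,2}\leq C\eps^{1/2}X .
\]
We apply Lemma \ref{lem:scalar}, use \eqref{eq:remainder} and $\lambda_i\geq\eps$, and sum over $i$:
\[
X\leq C(\kappa+\eps^{1/2})X+C\left(\eps^{-1/2}\Vert g\Vert_{1,2}+\delta^{-1/2}\Vert\tilde g\Vert\right).
\]
The first term is absorbed for small $\kappa$. Since $\Vert\Delta w\Vert\leq C\Vert\Delta z\Vert+C\eps^{3/2}\Vert z\Vert_{\infty,2}\leq CX$, this proves \eqref{eq:system}.

Taking $g=0$ gives $\Vert w\Vert\leq C\delta^{-1}\Vert\cL_\delta w\Vert$. By \eqref{eq:dissip}, the operator $I-\sum_lA_lT_l\Delta$ has norm at most $1+C\kappa<2$. Hence $\cL_1$ is invertible by a Neumann series, and the method of continuity on $[\delta,1]$ shows that $\cL_\delta$ is invertible.
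\end{proof}

\subsection{Regularity in the phase.}

Lemma \ref{lem:system} does not suffice for the nonlinear problem. For $v\in L^2$, the square $|v|^2$ is controlled in the norm $\Vert\cdot\Vert_{1,1}$ only, while \eqref{eq:system} requires $\Vert\cdot\Vert_{1,2}$. This is where we differentiate in the phase. We set $\Vert g\Vert_{\mathcal Y}=\sum_j\Vert g\Vert_{H^m(I_j)}$.

\begin{lemma}[{\bf From averaged to pointwise bounds}]\label{lem:phase}
Let $\delta\in(0,1]$ and $g\in H^m(\R)$ with $\Vert g\Vert_{\mathcal Y}<\infty$. Then
\begin{equation}\label{eq:Hm}
\Vert\Delta\cL_\delta^{-1}g\Vert_{H^m}\leq C\eps^{-1/2}\Vert g\Vert_{\mathcal Y}.
\end{equation}
Moreover, $\Vert v\Vert_{2,\infty}\leq C\Vert v\Vert_{H^1}$ for all $v\in H^1(\R)$. If $\Vert v_1\Vert_{H^m},\Vert v_2\Vert_{H^m}\leq\kappa$, then
\begin{equation}\label{eq:N}
\Vert\cN(v_1)-\cN(v_2)\Vert_{\mathcal Y}\leq C\left(\Vert v_1\Vert_{H^m}+\Vert v_2\Vert_{H^m}\right)\Vert v_1-v_2\Vert_{H^m}.
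\end{equation}
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lem:phase}}]
Let $w=\cL_\delta^{-1}g$. The $A_l$ have bounded derivatives and $\cL_\delta$ is invertible on $L^2$, so difference quotients show that $w\in H^m$. Differentiation commutes with all the shifts. Hence, for $1\leq n\leq m$,
\[
\cL_\delta w^{(n)}=g^{(n)}-\sum_l\sum_{n'=1}^n\binom n{n'}A_l^{(n')}\,T_l\Delta w^{(n-n')} .
\]
Here $\Vert A_l^{(n')}\Vert_{2,\infty}\leq C\eps^{3/2}$, by Proposition \ref{prop:approx} and \eqref{eq:psi}. So \eqref{eq:system} gives
\[
\Vert\Delta w^{(n)}\Vert\leq C\eps^{-1/2}\Vert g\Vert_{\mathcal Y}+C\eps\Vert\Delta w\Vert_{H^{n-1}},
\]
and \eqref{eq:Hm} follows by induction on $n$.

The second statement is the interpolation inequality $\Vert v\Vert_{L^\infty(I_j)}^2\leq C\Vert v\Vert_{L^2(I_j)}\Vert v\Vert_{H^1(I_j)}$, summed over $j$. For the third one, we write, with $v_t=v_2+t(v_1-v_2)$,
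\[
\cN(v_1)-\cN(v_2)=\sum_l\int_0^1\left((\partial_lF)[\overline U+v_t]-(\partial_lF)[\overline U]\right)dt\;T_l(v_1-v_2).
\]
The space $H^m(I_j)$ is an algebra, on which composition with a smooth function is Lipschitz on bounded sets. With $I_j^*=[j-N,j+N+1]$, the norm of this expression in $H^m(I_j)$ is thus at most
\[
C\left(\Vert v_1\Vert_{H^m(I_j^*)}+\Vert v_2\Vert_{H^m(I_j^*)}\right)\Vert v_1-v_2\Vert_{H^m(I_j^*)} .
\]
We sum over $j$ with the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Resolution of the damped problem.}

\begin{proposition}[{\bf Solution of the damped problem}]\label{prop:damped}
For every $\delta\in(0,1]$, equation \eqref{eq:damped} has a solution $w_\delta\in H^m(\R)$ such that $\Vert\Delta w_\delta\Vert_{H^m}\leq C\eps^{3/2}$.
\end{proposition}

\begin{proof}[{\bf Proof of Proposition \ref{prop:damped}}]
Consider the map $\mathcal T(v)=\Delta\cL_\delta^{-1}(\cE-\cN(v))$. By Proposition \ref{prop:approx} and \eqref{eq:psi}, $\Vert\cE\Vert_{\mathcal Y}\leq C\eps^2$. So \eqref{eq:Hm} gives $\Vert\mathcal T(0)\Vert_{H^m}\leq C_1\eps^{3/2}$. On the closed ball of radius $2C_1\eps^{3/2}$ of $H^m$, \eqref{eq:Hm} and \eqref{eq:N} show that $\mathcal T$ is Lipschitz with constant $C\eps\leq\frac12$. It maps this ball into itself and has a fixed point $v$ there. We take $w_\delta=\cL_\delta^{-1}(\cE-\cN(v))$.
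\end{proof}

\section{Construction and stability of weak profiles of any speed.}\label{sec:weak}

\subsection{Removing the damping.}

\begin{proof}[{\bf Proof of Theorem \ref{thm:weak} (i)}]
Let $v_\delta=\Delta w_\delta$ and $U_\delta=\overline U+v_\delta$. By \eqref{eq:link},
\[
T_{-s}U_\delta-H[U_\delta]=-\delta\,T_{-s}v_\delta .
\]
Along a sequence $\delta\to0$, $v_\delta$ converges weakly in $H^m$ and locally uniformly to a function $v$ with $\Vert v\Vert_{H^m}\leq C\eps^{3/2}$. Then $U=\overline U+v$ is continuous and solves \eqref{eq:profile} at every point. A function of $H^1(\R)$ tends to zero at infinity, so $U(\pm\infty)=u_\pm$. Finally, $\overline U-u_--\phi[u]$ and its first $m$ derivatives are $O(\eps^2\psi)$, so its $H^m$ norm is $O(\eps^{3/2})$. The Lax-Friedrichs scheme is treated in Appendix A.
\end{proof}

\subsection{The profile attracts perturbations of zero mass.}

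\begin{proof}[{\bf Proof of Theorem \ref{thm:weak} (ii)}]
We first transfer Lemma \ref{lem:system} to the grid. Replace $\R$ by the set of pairs $(n,j)\in\Z^2$, with the counting measure. Define $(T_1z)^n_j=z^n_{j+1}$ and $(T_{-s}z)^n_j=z^{n+1}_j$. Evaluate all coefficients and weights at $x=x_0+j-sn$, and replace any interval by the set of pairs for which $x$ belongs to it. The proofs of Lemmas \ref{lem:scalar} and \ref{lem:system} never differentiate the unknown. They only use that $T_1$ and $T_{-s}$ preserve the measure and shift $x$ by $1$ and $-s$. They hold word for word in this setting.

The Neumann series and the method of continuity also apply to $\cL_\delta$ as a map from the $\ell^2$ sequences supported in $n\geq0$ to those supported in $n\geq-1$. Hence, if $g$ is supported in $n\geq-1$, then $\cL_\delta^{-1}g$ is the solution of the forward recursion which vanishes for $n<0$. We let $\delta\to0$ in \eqref{eq:system}. By Fatou's lemma, the solution of $\cL_0w=g$ which vanishes for $n<0$ satisfies
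\begin{equation}\label{eq:grid}
\Vert\Delta w\Vert_{\ell^2(\Z^2)}\leq C\eps^{-1/2}\Vert g\Vert_{1,2}.
\end{equation}

Now let $U_j^n=U(x_0+j-sn)$. The solution of \eqref{eq:scheme} is $u^n=U^n+\Delta w^n$, where
\[
w^{n+1}=w^n-F[U^n+\Delta w^n]+F[U^n],\q' n\geq0 .
\]
We set $w^n=0$ for $n<0$. Then $\cL_0w=g$, with $g^n=0$ for $n<-1$, $g^{-1}=w^0$, and
\[
|g|\leq C\sum_{l,l'}\left(|T_lv|+|T_l\Delta w|\right)|T_{l'}\Delta w|\qquad\text{for }n\geq0,
\]
as long as $\Delta w$ is small. Here $v=U-\overline U$ satisfies $\Vert v\Vert_{2,\infty}\leq C\eps^{3/2}$, by Lemma \ref{lem:phase}. Let $Y_t^2=\sum_{n\leq t}\Vert\Delta w^n\Vert_{\ell^2}^2$. We apply \eqref{eq:grid} to the source cut off to $n<t$, which does not change $w^n$ for $n\leq t$. As $\ell^2\subset\ell^\infty$ on each cell, we get
\[
Y_t\leq C_2\,\eps^{-1/2}\left(\Vert w^0\Vert_{\ell^1}+\eps^{3/2}Y_{t-1}+Y_{t-1}^2\right),\qquad Y_{-1}=0 .
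\]
If $C_2\eps\leq\frac14$ and $\Vert w^0\Vert_{\ell^1}\leq\eps/(8C_2^2)$, an induction gives $Y_t\leq2C_2\eps^{-1/2}\Vert w^0\Vert_{\ell^1}$ for all $t$. This bound is $O(\eps^{1/2})$, so $\Delta w$ does remain small.
\end{proof}

\section{Construction of strong profiles through a slab.}\label{sec:strong}

We now drop (H1)-(H2). Let $K\subset\R^d$ be compact and convex. We assume that $f$ and an entropy pair $(S,Q)$ are continuous on $K$ and smooth in its interior, where $Q'=S'f'$ and $S''>0$. The scheme is subject to two conditions.
\begin{enumerate}
\item[(E1)] $F$ is continuous on $K^{2N}$, and $H$ maps $K$-valued sequences to $K$-valued sequences.
\item[(E2)] There is a continuous function $\cQ$ on $K^{2N}$, with $\cQ(u,\dots,u)=Q(u)$, such that every $K$-valued sequence satisfies
\[
\cD[u]:=S(u)-\Delta\cQ[u]-S(H[u])\geq0 .
\]
Moreover, $\cD[u]$ vanishes identically on $\Z$ only if $u$ is constant.
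\end{enumerate}
For $\bar u$ in the interior of $K$ and $u\in K$, we define
\begin{align*}
S_{\bar u}(u)&=S(u)-S(\bar u)-S'(\bar u)(u-\bar u)\geq0,\\
\Phi_{\bar u}(u)&=Q(u)-Q(\bar u)-S'(\bar u)(f(u)-f(\bar u))-sS_{\bar u}(u).
\end{align*}

\begin{proposition}[{\bf Strong shocks}]\label{prop:strong}
Assume {\rm (E1)-(E2)} and let $s$ be rational. Let $u_-$ be an interior point of $K$ such that all the eigenvalues of $f'(u_-)$ are larger than $s$. Assume that:
\begin{enumerate}
\item[(a)] there is an interior point $u^*$ of $K$ with $\Phi_{u^*}(u_-)<0$;
\item[(b)] every solution $u\in K$ of $f(u)-su=f(u_-)-su_-$ is equal to $u_-$ or to $u_+$.
\end{enumerate}
Then there is a discrete shock profile from $u_-$ to $u_+$, with values in $K$.
\end{proposition}

Write $s=p/q$ in lowest terms. In this Section, all functions $U$ are constant on the intervals $[i/q,(i+1)/q)$, $i\in\Z$. By (E2), a $K$-valued function with $\cD[U]\equiv0$ is $1$-periodic.

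\subsection{The entropy flux.}

Let $\cQ_{\bar u}=\cQ-Q(\bar u)-S'(\bar u)(F-f(\bar u))$. For a $K$-valued function $U$, we introduce two fluxes averaged over the phase:
\[
\mathcal J(x)=\int_{x-1}^xF[U]-\int_{x-s}^xU,\qquad\Psi_{\bar u}(x)=\int_{x-1}^x\cQ_{\bar u}[U]-\int_{x-s}^xS_{\bar u}(U).
\]
They are bounded, and their values at $x$ depend only on $U$ in $[x-R_0,x+R_0]$, with $R_0=N+|s|$. For a constant $u$, they are equal to $f(u)-su$ and $\Phi_{\bar u}(u)$. A direct computation gives, almost everywhere,
\begin{equation}\label{eq:fluxes}
\mathcal J'=T_{-s}U-H[U],\qquad\Psi_{\bar u}'=-\cD[U]+S_{\bar u}(T_{-s}U)-S_{\bar u}(H[U]).
\end{equation}
In particular,
\begin{equation}\label{eq:monotone}
\Psi_{\bar u}'\leq-\cD[U]\leq0\qquad\text{wherever}\quad T_{-s}U=H[U]\quad\text{or}\quad T_{-s}U=\bar u .
\end{equation}

The function $\Phi_{u_-}$ and its gradient vanish at $u_-$. Its Hessian there is the symmetric matrix $S''(u_-)(f'(u_-)-s)$, which is positive definite by our assumption on the eigenvalues. Using also (a) and the continuity of $\cQ_{u^*}$ and $S_{u^*}$, we fix a \emph{normalization level} $\eta>0$ such that
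\begin{align}
&\Phi_{u_-}(u)>0&&\text{if}\quad0<|u-u_-|\leq\eta,\label{eq:isolated}\\
&\Psi_{u^*}(-R_0)<0&&\text{if}\quad\sup_{x\leq0}|U(x)-u_-|\leq\eta .\label{eq:excluded}
\end{align}

\subsection{Resolution of the slab problem.}

For an integer $L\geq2R_0$ and $\tau\in[0,1]$, we consider
\[
[P_{\tau,L}]\qquad\begin{cases}
U(x)=H[U](x+s),&-L\leq x<L,\\
U(x)=u_-,&x<-L,\\
U(x)=(1-\tau)u_-+\tau u^*,&x\geq L .
\end{cases}
\]

\begin{lemma}[{\bf Normalized solution in the slab}]\label{lem:slab}
For some $\tau\in[0,1]$, the problem $[P_{\tau,L}]$ has a $K$-valued solution such that $\mathcal M(U):=\sup_{x\leq0}|U(x)-u_-|=\eta$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lem:slab}}]
The unknown is a point of $(\R^d)^{2Lq}$. Let $\mathcal K_\tau$ be the map which projects each component on $K$, completes the result by the boundary values, and returns $H[\,\cdot\,](x+s)$ for $-L\leq x<L$. By (E1), it is continuous in $(\tau,U)$ and takes its values in $K^{2Lq}$. Its fixed points are the $K$-valued solutions of $[P_{\tau,L}]$. Let $\mathcal B_0$ be an open ball containing $K^{2Lq}$, so that $\deg(\mathrm{Id}-\mathcal K_\tau,\mathcal B_0,0)=1$. Let $\mathcal B=\mathcal B_0\cap\{\mathcal M<\eta\}$.

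Suppose that $U$ is a fixed point for $\tau=0$. By \eqref{eq:monotone}, $\Psi_{u_-}'\leq-\cD[U]$ on $\R$. Since $\Psi_{u_-}$ vanishes near $\pm\infty$, we get $\cD[U]\equiv0$. Then $U$ is $1$-periodic, so $U\equiv u_-$. By excision, $\deg(\mathrm{Id}-\mathcal K_0,\mathcal B,0)=1$.

Suppose that $U$ is a fixed point for $\tau=1$. Then $\Psi_{u^*}$ is nonincreasing on $[-L+s,+\infty)$ and vanishes near $+\infty$. Hence $\Psi_{u^*}(-R_0)\geq0$, and \eqref{eq:excluded} gives $\mathcal M(U)>\eta$. So $\deg(\mathrm{Id}-\mathcal K_1,\mathcal B,0)=0$.

By homotopy invariance, some $\mathcal K_\tau$ has a fixed point on $\partial\mathcal B$. It lies in $K^{2Lq}\subset\mathcal B_0$, so that $\mathcal M(U)=\eta$.
\end{proof}

\subsection{The limit has the required end states.}

\begin{proof}[{\bf Proof of Proposition \ref{prop:strong}}]
Let $U_L$ be given by Lemma \ref{lem:slab}. Choose $x_L\in[-L,0]\cap q^{-1}\Z$ with $|U_L(x_L)-u_-|=\eta$. Along a subsequence, $T_{x_L}U_L$ converges locally uniformly to a $K$-valued function $U$, and $-L-x_L$ converges to some $x_-\in[-\infty,0]$. The limit satisfies $U(x)=H[U](x+s)$ for $x\geq x_-$, and $U(x)=u_-$ for $x<x_-$. Moreover,
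\[
|U(0)-u_-|=\eta,\qquad|U-u_-|\leq\eta\quad\text{on }(-\infty,0].
\]
If $x_-$ is finite, then $x_L\to-\infty$ and this last bound holds on all of $\R$.

By \eqref{eq:monotone}, the flux $\Psi_{u_-}$ of $U_L$ is nonpositive on $(-\infty,L+s]$. Hence the flux $\Psi:=\Psi_{u_-}$ of $U$ is nonpositive on $\R$. It is bounded and $\Psi'\leq-\cD[U]$, so that $\cD[U]$ is integrable.

Let $W$ be a limit of translates $T_{y_n}U$, with $y_n\in q^{-1}\Z$ and $y_n\to\pm\infty$. It solves \eqref{eq:profile}, and $\cD[W]\equiv0$. So $W$ is $1$-periodic, whence $H[W]=W$, and $W$ is also $s$-periodic. As $p$ and $q$ are coprime, $W$ is a constant, and $\Phi_{u_-}(W)=\Psi(\pm\infty)\leq0$.

At $-\infty$, we have $|W-u_-|\leq\eta$, so $W=u_-$ by \eqref{eq:isolated}. Thus $U(-\infty)=u_-$ and $\Psi(-\infty)=0$. If $\Psi(+\infty)$ were zero, $U$ would be $1$-periodic, hence equal to $u_-$, against the normalization. Therefore every limit $W$ at $+\infty$ has $\Phi_{u_-}(W)<0$, and so $|W-u_-|>\eta$. This forces $x_-=-\infty$, that is, $U$ solves \eqref{eq:profile} on $\R$. By \eqref{eq:fluxes}, $\mathcal J$ is constant, which gives $f(W)-sW=f(u_-)-su_-$. By (b), $W=u_+$. Hence $U(+\infty)=u_+$.
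\end{proof}

\section*{Appendix A: The Lax-Friedrichs scheme as an upwind scheme.}

The scheme \eqref{eq:LF} satisfies neither (H2) nor the strictness in (E2), because odd and even cells decouple. Set
\[
\widehat f(u)=\tfrac12(u+f(u)),\qquad\widehat s=\tfrac12(1+s),\qquad\widehat U(y)=U(2y).
\]
Equation \eqref{eq:profile} for \eqref{eq:LF}, written at $x=2y-1$, is
\begin{equation}\label{eq:upwind}
\widehat U(y-\widehat s)=\widehat U(y)-\Delta\widehat f(\widehat U)(y).
\end{equation}
This is the profile equation of the upwind scheme for the flux $\widehat f$. The change of flux preserves (H1) and the Lax shocks. The new eigenvalues $\widehat a_i=\frac12(1+a_i)$ lie in $(0,1)$ when $|a_i|<1$. Since
\[
|1-\widehat a_i(1-e^{-\mathrm i\zeta})|^2=1-\widehat a_i(1-\widehat a_i)\,|1-e^{-\mathrm i\zeta}|^2,
\]
(H2) holds for the upwind scheme. This proves the last assertion of Theorem \ref{thm:weak}.

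\section*{Appendix B: Proof of Theorem \ref{thm:strong}.}

Both schemes are invariant under $(x,\sv)\mapsto(-x,-\sv)$, so we may consider a $1$-shock. Let $\snd=\sqrt{\pr'(\rho)}$ be the sound speed. Then $\sv_{\rm up}=\sv_-$, and $b:=\sv_--s>\snd_-$. We take
\[
S=\tfrac12\rho\sv^2+\frac{\pr}{\gamma-1},\qquad Q=\sv(S+\pr),\qquad K=\{0\}\cup\left\{\rho>0,\ |\sv-s|+\frac{2\snd}{\gamma-1}\leq\frac{\gamma+1}{\gamma-1}\,b\right\}.
\]
In the variables $(\rho,\rho\sv)$, the set $K$ is compact and convex. The functions $f,S,Q$ are continuous on $K$, and $S$ is strictly convex on $K$. At the states of $K$ with $\rho>0$, we have $|\sv|+\snd\leq\Gamma$.

\step{Step 1: The hypotheses on the shock.}
The state $u_-$ is interior to $K$ because $\snd_-<b$, and the eigenvalues $\sv_-\pm\snd_-$ exceed $s$. In (b), the mass flux $\rho(\sv-s)=\rho_-b$ is positive, and the momentum equation prescribes the value of $(\rho_-b)^2/\rho+\pr(\rho)$. This function of $\rho$ is strictly convex, so $u_\pm$ are the only solutions.

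For (a), a direct computation gives
\[
\Phi_{\bar u}(u)=\rho(\sv-s)\left(\frac{(\sv-\bar\sv)^2}2+\frac{\snd^2-\bar\snd^2}{\gamma-1}\right)-(\bar\sv-s)(\pr-\bar\pr).
\]
Let $u^*$ have velocity $s$ and sound speed $b\sqrt{(\gamma+1)/2}$. It is interior to $K$, since $\sqrt{2(\gamma+1)}<\gamma+1$. Moreover $\Phi_{u^*}(u_-)=\rho_-b\,(\snd_-^2-b^2)/(\gamma-1)<0$.

\step{Step 2: The Riemann problem.}
We use the following classical properties of the explicit solution $\cW(x/t;u_l,u_r)$ of the Riemann problem for \eqref{eq:gas}, vacuum included, see \cite{Dafermos,DCL,Hoff}. The set $K$ is defined by an upper bound on $\sv+2\snd/(\gamma-1)$ and a lower bound on $\sv-2\snd/(\gamma-1)$, and it is invariant. For data in $K$, the solution consists of shocks and continuous rarefaction waves, with speeds in $[-\Gamma,\Gamma]$. It depends continuously on the data in $L^1_{\rm loc}$. For $t>\Gamma$, the entropy production
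\[
\Pi(u_l,u_r)=t\left(S(u_l)+S(u_r)\right)+Q(u_l)-Q(u_r)-\int_{-t}^tS(\cW(\xi;u_l,u_r))\,d\xi
\]
is nonnegative, and it vanishes only if there is no shock. We now check (E1)-(E2) by the averaging argument of \cite{HLL}.

\step{Step 3: The Lax-Friedrichs scheme.}
Let $\Gamma<1$. We work with \eqref{eq:upwind}, whose entropy pair is $(S,\widehat Q)$ with $\widehat Q=\frac12(S+Q)$. This only divides $\Phi_{\bar u}$ by two, so Step 1 applies. We take $\cQ[u]=\widehat Q(u)$. With $\cW=\cW(\cdot\,;u_{j-1},u_j)$,
\[
H[u]_j=\frac12\int_{-1}^1\cW\in K,\qquad\cD[u]_j=\frac12\Pi(u_{j-1},u_j)+\frac12\int_{-1}^1S(\cW)-S(H[u]_j).
\]
By Jensen's inequality, $\cD[u]_j\geq0$. Equality forces $\cW$ to be constant on $(-1,1)$, that is $u_{j-1}=u_j$.

\step{Step 4: The Godunov scheme.}
Let $\Gamma<\frac12$. The Godunov flux is $F(u_l,u_r)=f(u_l)+\frac12u_l-\int_{-1/2}^0\cW$, and we take
\[
\cQ(u_l,u_r)=Q(u_l)+\tfrac12S(u_l)-\int_{-1/2}^0S(\cW).
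\]
Both are continuous on $K^2$. Let $\widetilde u$ be the exact solution at time one, for the data equal to $u_j$ on $(j-\frac12,j+\frac12)$. Then
\[
H[u]_j=\int_{j-1/2}^{j+1/2}\widetilde u\in K,\qquad\cD[u]_j=\Pi(u_{j-1},u_j)+\int_{j-1/2}^{j+1/2}S(\widetilde u)-S(H[u]_j)\geq0 .
\]
If $\cD[u]\equiv0$, there is no shock and $\widetilde u$ is constant on each cell. Being continuous, $\widetilde u$ is constant, and so is $u_j=\widetilde u(j)$.

In both cases Proposition \ref{prop:strong} applies, and Theorem \ref{thm:strong} is proved. \qed

\end{document}
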